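\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bS}{\mathbb S}
\newcommand{\bI}{\mathbb I}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\rr}{\mathsf r}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

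\begin{document}
\title{Finite-time pinch-off of the $Z$-pinch in plasma: Viscous case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $z$-pinch is a plasma column held together by the magnetic field of an axial current. We prove that its sausage instability can cut the column in finite time. We work with the three-dimensional viscous compressible MHD system with a free plasma-vacuum boundary, a constant current and any adiabatic exponent $\gamma>1$. We construct classical solutions of long axial period which start arbitrarily close in $C^k$ to the skin-current $z$-pinch and whose radius tends to zero at one point per period. The density and the magnetic field blow up there, while the energy stays bounded. A continuum of collapse rates occurs.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem in Eulerian coordinates}

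Let $(r,\theta,z)$ be cylindrical coordinates in the vessel $\{r<r_w\}$, and let all functions have period $L$ in $z$. The plasma fills a region $\Omega(t)$ around the axis, with free boundary $\Sigma(t)$ and outer normal $\mathbf n$. The rest of the vessel is a vacuum $\Omega^v(t)$. We study the system considered by Bian-Guo-Tice \cite{BGT2}:
\begin{equation}\label{mhd}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\quad \partial_tB=\nabla\times(u\times B),\quad \dv B=0&\text{in }\Omega(t),\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla(p+\frac12|B|^2)-\dv\bS(\nabla u)=B\cdot\nabla B&\text{in }\Omega(t),\\
\dv\widehat B=0,\quad\nabla\times\widehat B=0&\text{in }\Omega^v(t),\\
\mathbf n\cdot B=\mathbf n\cdot\widehat B=0,\quad (p+\frac12|B|^2-\frac12|\widehat B|^2)\mathbf n=\bS(\nabla u)\mathbf n&\text{on }\Sigma(t),\\
\widehat B_r=0&\text{on }r=r_w.
\end{cases}
\end{equation}
The surface $\Sigma(t)$ moves with the fluid. The pressure is $p=p_0\rho^\gamma$ with $\gamma>1$, and
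\[
\bS(A)=\mu_1\big(A+A^T-\tfrac23(\tr A)\bI\big)+\mu_2(\tr A)\bI
\]
with constant viscosities $\mu_1,\mu_2>0$. The total current is prescribed: the circulation of $\widehat B$ around the plasma is a constant $2\pi I_0\ne0$.

\subsection{Background}

The linear instability of a column carrying a surface current was found by Kruskal-Schwarzschild \cite{KS} and Tayler \cite{Ta}. In the axisymmetric, or sausage, instability the magnetic pressure $I_0^2/2r^2$ is largest where the column is thinnest, so a neck tends to narrow further. The basic question about the nonlinear stage is whether the neck can close.

Book-Ott-Lampe \cite{BOL} and Trubnikov-Zhdanov \cite{TZ} studied this stage in one-dimensional inviscid long-wave models, which can be linearized by a hodograph transformation and have collapsing solutions. These models omit the short waves, which grow much faster than the neck evolves. Indeed, in the simulations of Garanin-Dolinskii \cite{GD}, short-wave perturbations produce turbulence that stops the collapse.

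For the full equations, Bian-Guo-Tice \cite{BGT1,BGT2} proved the linear instability of $z$-pinches with distributed current, without and with viscosity. Bian \cite{Bi} passed from linear to nonlinear instability for ideal plasma columns in analytic spaces. That result follows a perturbation until it reaches a small fixed size. Finite-time singularities of the free boundary in MHD were constructed by Hao-Yang \cite{HY}, Hong-Luo-Zhao \cite{HLZ} and C\'ordoba-Enciso-Hernandez \cite{CEH}. They are of splash type, meaning that two parts of the surface meet across the vacuum. Collapsing cavities for the incompressible Euler equations are constructed in \cite{LY}. We know of no earlier proof that a magnetically confined column can break. In this paper we follow the sausage instability for \eqref{mhd} from a neighborhood of the equilibrium to the breaking point.

\section{Steady state and main results}

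\subsection{The equilibrium for the skin-current $z$-pinch}

If $\Omega(t)$ is axisymmetric, the fields
\begin{equation}\label{fields}
B=0,\qquad\widehat B=\frac{I_0}{r}e_\theta
\end{equation}
satisfy all the magnetic equations in \eqref{mhd}. What remains is the compressible Navier-Stokes system with the external pressure $V=I_0^2/2r^2$ on $\Sigma(t)$. A cylinder at rest with constant pressure $p=V|_\Sigma$ is a steady state, the skin-current $z$-pinch of \cite{KS}. Set
\[
n=\frac1{\gamma-1}.
\]
We choose the units of length, mass and time so that the steady state is
\begin{equation}\label{steady}
\Omega=\{r<1\},\quad\rho=1,\quad u=0,\qquad\text{with}\quad p_0=\frac1{n+1},\quad V=\frac{p_0}{r^2}.
\end{equation}
No restriction is placed on $\mu_1,\mu_2>0$ or on $r_w>1$.

\subsection{Lagrangian formulation}

Let $\ep=1/L$, $\bT=\mathbb R/\mathbb Z$, and let $\bD\subset\mathbb R^2$ be the unit disc. We use the slow time $s=s_0+\ep t\in[s_0,0)$ and particle labels $(x,Y)\in\bT\times\bD$. The position of a particle is $(\bX,Z/\ep)\in\mathbb R^2\times\mathbb R$, with $Z-x$ periodic in $x$, and
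\[
\rho=J^{-1},\qquad J=\det\frac{\partial(\bX,Z)}{\partial(Y,x)}.
\]
All scalars, vectors and tensors on $\bD$ are $O(2)$-equivariant. We write $\bar f$ for the mean of $f$ over $\bD$, and $\tilde f=f-\bar f$.

The momentum equation and the stress condition together say that
\begin{equation}\label{weak}
\frac1\pi\int\Big[Z_{ss}Z'+\ep^2\bX_{ss}\cdot\bX'+J\big(\bS(\nabla u)-p\bI\big):\nabla\chi\Big]dY\,dx\,ds+d\mathcal V(\bX',Z')=0
\end{equation}
for all $\chi=(\bX',Z'/\ep)$ with compact support in $s_0<s<0$. Here $\nabla$ is the Eulerian gradient, and $d\mathcal V$ is the first variation of
\[
\mathcal V=p_0\int\big(Z_x\log|\bX|^2\big)\big|_{|Y|=1}\,dx\,ds.
\]
This variation equals $\frac\ep\pi\int\!\int_{\Sigma}V\chi\cdot\mathbf n\,ds$. Throughout, a prime marks a test function and never a derivative.

\subsection{Main results}

We write $f\approx g$ if $f/g$ lies between two positive constants.

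\begin{thm}\label{main}
Let $\gamma>1$, $\mu_1,\mu_2>0$ and $r_w>1$. Let $k\ge2$ be an integer, let $\vartheta>0$, and let
\begin{equation}\label{dcond}
1<d<2,\qquad\frac{2n+6}{d+1}\notin\mathbb N.
\end{equation}
For every sufficiently large period $L$ there are a time $T<\infty$ and an axisymmetric solution of \eqref{mhd}, \eqref{fields} on $0\le t<T$, with $\Omega(t)=\{r<h(t,z)\}$ and with $h,\rho,u$ of class $C^k$ up to the boundary, which has the following properties.
\begin{itemize}
\item[1)] It has the same mass as the steady state \eqref{steady}, and
\[
\|h(0)-1\|_{C^k}+\|\rho(0)-1\|_{C^k}+\|u(0)\|_{C^k}<\vartheta.
\]
\item[2)] Away from $z\in L\mathbb Z$ it extends in $C^k$ to $t=T$, with $h>0$ and $\rho>0$. Moreover $\sup h<r_w$, and the kinetic, internal and magnetic energies are bounded on $[0,T)$.
\item[3)] The column pinches off at $(t,z)=(T,0)$. As $(t,z)\to(T,0)$,
\begin{equation}\label{shape}
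h(t,z)\approx\Big((T-t)^{\frac1d}+|z|^{\frac1{d-1}}\Big)^{\frac\gamma{\gamma-1}},\qquad\rho^\gamma h^2\to1,
\end{equation}
and $(T-t)^{-\frac{\gamma}{(\gamma-1)d}}\min_zh(t,z)$ has a positive limit. In particular,
\[
\max\rho\approx(T-t)^{-\frac2{(\gamma-1)d}},\qquad\max|\widehat B|\approx(T-t)^{-\frac\gamma{(\gamma-1)d}}.
\]
\end{itemize}
\end{thm}

\begin{rmk}
Condition \eqref{dcond} removes finitely many values of $d$. For $\gamma=5/3$ we obtain $\min h\approx(T-t)^\beta$ for every $\beta\in(\frac54,\frac52)$ other than $2$. Thus the equations do not select a single rate of collapse.
\end{rmk}

\begin{rmk}
The theorem concerns the skin-current pinch, not the distributed currents of \cite{BGT2}. The lower bound on $L$ depends on $k$ and $\vartheta$, so the perturbations are arbitrarily small as periodic perturbations of the infinite column, but not at a fixed period. The data are specially chosen. We do not claim that the collapse is stable, and \cite{GD} suggests that it is not.
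\end{rmk}

We now describe the difficulties and the ideas of the proof. If each cross-section moves as a whole and satisfies $p=V$, then \eqref{weak} reduces to the elliptic equation
\begin{equation}\label{lw}
Z_{ss}+(\log Z_x)_x=0,\qquad h^2=Z_x^{-(n+1)}.
\end{equation}
In Section 3 we apply the hodograph transformation, as in \cite{BOL,TZ}, and take for $-s$ the Green function of a domain with a conical end. The pole corresponds to the equilibrium and the end to a pinch-off at one point. The angle of the cone determines $d$.

In Section 4 we correct this solution to any order. The condition $d<2$ means that viscosity acts across the neck much faster than the neck collapses, although it is negligible along the neck.

The main difficulty is to remove the remaining error. Waves whose length is the neck radius grow at a rate much larger than $(T-t)^{-1}$, so forward estimates are useless. Viscosity rules out solving backward from the singular time. In Section 5 we therefore solve the linearized problem in space-time, with no initial or final condition, in a space with a weight $e^{M\omega}$ which increases in time. Conjugation by the weight produces $M$ times the viscous dissipation, with the same sign as the inertia and the destabilizing magnetic term. Only compression has the opposite sign. We reverse that sign by a reflection of the test function, which succeeds because $\gamma>1$. A penalty term is still needed on the mean axial displacement, and it is removed by inverting the linearization of \eqref{lw}. Section 6 concludes by a contraction.

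The use of approximate solutions of high order is familiar from Grenier \cite{Gr}. The addition of a multiple of the dissipation to the potential energy is modeled on \cite{GT,BGT2}, where the multiple has the other sign. The reflection is an instance of $T$-coercivity \cite{BCZ}.

\section{The long-wave solution}

\subsection{Construction in the hodograph plane}

Fix $d$ as in \eqref{dcond}, and fix $R_1\in(0,1)$ with $R_1^{-n-1}<r_w$.

\begin{prop}\label{hodo}
There are smooth functions $R>R_1$, $W$ and $Z_0-x$ on $((-\infty,0]\times\bT)\setminus\{(0,0)\}$ such that $Z_0$ solves \eqref{lw} and
\[
\partial_xZ_0=R^2,\qquad\partial_sZ_0=2W,\qquad Z_0(s,0)=0,\qquad|W|\le CR.
\]
They have the following properties.

(i) As $s\to-\infty$, $(R,W)\to(1,0)$ in $C^j(\bT)$ for every $j$.

(ii) Near the origin $R^{-1}\approx|s|^{1/d}+|x|^{1/(d+1)}$, and $|s|^{1/d}\max_xR$ has a positive limit as $s\to0$.

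(iii) Write $R+iW=e^{\sigma+i\theta}$. Then $(\sigma,\theta)$ are coordinates. On any set $\{s\ge s_0\}$, the frames $(\partial_\sigma,\partial_\theta)$ and
\[
X_0=R^{-d}\partial_s,\qquad X_1=R^{-d-1}\partial_x
\]
are combinations of each other, with coefficients that are bounded together with all their derivatives in $(\sigma,\theta)$.
\end{prop}

\begin{proof}
{\bf Step 1: a Green function.} In the half-plane $R>0$, the equation $\dv(R^{-1}\nabla f)=0$ reads
\begin{equation}\label{L0}
\mathcal Lf:=f_{\sigma\sigma}-f_\sigma+\cos\theta\,\partial_\theta\Big(\frac{f_\theta}{\cos\theta}\Big)=0.
\end{equation}
The first Dirichlet eigenvalue of $-\cos\theta\,\partial_\theta(\cos\theta)^{-1}\partial_\theta$ on $(-\theta_0,\theta_0)$ decreases continuously from $\infty$ to $2$ as $\theta_0$ increases from $0$ to $\pi/2$, the limiting eigenfunction being $\cos^2\theta$. Choose $\theta_0<\pi/2$ so that this eigenvalue is $d(d+1)$, and let $\phi>0$ be the eigenfunction.

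Let $\mathcal U\subset\{|\theta|<\theta_0\}$ be a smooth convex domain which is symmetric in $W$, contains $(1,0)$, has closure in $\{R>R_1\}$, and agrees with the cone outside a compact set. Let $s$ solve
\[
\dv(R^{-1}\nabla s)=\delta_{(1,0)}\ \text{ in }\mathcal U,\qquad s=0\ \text{ on }\partial\mathcal U,
\]
with finite energy away from the pole. It is obtained by subtracting a local fundamental solution and using the Lax-Milgram lemma, with Poincar\'e's inequality in $\theta$. Separation of variables shows that $s\to0$ at infinity, so $s<0$ by the maximum principle. Hence its first angular coefficient does not vanish:
\begin{equation}\label{sasy}
s=-ce^{-d\sigma}\phi(\theta)+O(e^{-d_1\sigma}),\qquad c>0,\quad d_1>d,
\end{equation}
and this expansion may be differentiated any number of times.

{\bf Step 2: $s$ has no critical point.} By Hopf's lemma and \eqref{sasy}, $\nabla s\ne0$ wherever $|s|$ is small. A level set on which $|s|$ is small and positive is compact. By the maximum principle it is a single Jordan curve around the pole. The field $\nabla s$ has index one on this curve, and also on a small circle around the pole. Critical points of $s$ are isolated and have negative index \cite{HW}, so there are none.

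{\bf Step 3: inversion.} The form $dx=R^{-1}(s_R\,dW-s_W\,dR)$ is closed and has period one around the pole. It defines $x\in\bT$, which is strictly monotone on each level curve of $s$. We fix the constant by $x\to0$ at infinity, so that
\begin{equation}\label{xasy}
x=-\frac{c}{d+1}e^{-(d+1)\sigma}\frac{\phi_\theta}{\cos\theta}+O(e^{-(d_1+1)\sigma}).
\end{equation}
Thus $(s,x)$ maps $\overline{\mathcal U}\setminus\{(1,0)\}$ diffeomorphically onto $((-\infty,0]\times\bT)\setminus\{(0,0)\}$. The inverse satisfies
\[
RR_s=W_x,\qquad RW_s=-R_x.
\]
The first equation gives $Z_0$ and the second gives \eqref{lw}. By symmetry $W(s,0)=0$, so we may take $Z_0(s,0)=0$.

As $s\to-\infty$ the level curves shrink to the pole, so $(R,W)\to(1,0)$ uniformly. Both $R$ and $W$ solve $(Rf_s)_s+(R^{-1}f_x)_x=0$, and the De Giorgi and Schauder estimates give (i). The conserved integral $\int R^2dx$ is then equal to one, so $Z_0-x$ is periodic. Finally (ii) and (iii) follow from \eqref{sasy} and \eqref{xasy}, because $\phi$ and $\phi_\theta$ have no common zero.
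\end{proof}

\subsection{Function spaces and two right inverses}

By (i), we can fix $s_0\le-1$ so that the radius $R^{-n-1}$, the density $R^{2n}$ and the velocity $2W$ at $s=s_0$, as functions of $Z_0$, are at total $C^k$ distance less than $\vartheta/2$ from $1,1,0$. Let
\[
\cS=([s_0,0]\times\bT)\setminus\{(0,0)\},\qquad dm=R^{2d+1}ds\,dx\approx d\sigma\,d\theta.
\]
We denote words in $X_0,X_1$ by $X^\alpha$. The product $\ip\cdot\cdot$ and the norm $\|\cdot\|$ are those of $L^2(dm\,dY/\pi)$. The space $H^j$ is defined by the derivatives $X^\alpha\partial_Y^\beta$ of order at most $j$. By (iii) it is the usual Sobolev space in $(\sigma,\theta,Y)$, on a domain with a cylindrical end. Let $\cC^m$ be the space of $f$ such that every $R^mX^\alpha\partial_Y^\beta f$ is bounded. Then $X_j\log R\in\cC^0$, and
\begin{equation}\label{emb}
\cC^{m_1}\subset\bigcap_jR^{-m}H^j\subset\cC^m\qquad(m<m_1).
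\end{equation}
The normalized linearization of \eqref{lw} is
\[
Pf=R^{-1-d}\big[\zeta_{ss}+(R^{-2}\zeta_x)_x\big],\qquad\zeta=R^{1-d}f.
\]

\begin{lem}\label{inv}
(i) For $m$ outside a discrete set, $P$ has a right inverse which is bounded from $R^{-m}H^j$ to $R^{-m}H^{j+2}$ for all $j$.

(ii) If $a>0$ and $a/(d+1)\notin\mathbb N$, then $X_0:\cC^a\to\cC^a$ has a continuous right inverse.
\end{lem}

\begin{proof}
(i) In hodograph coordinates, $\zeta_{ss}+(R^{-2}\zeta_x)_x=|\nabla_{\sigma,\theta}s|^{-2}\mathcal L\zeta$, and $|\nabla_{\sigma,\theta}s|\approx R^{-d}$. Extend the right side from $\cS$ to the strip $\mathbb R\times(-\theta_0,\theta_0)$. There we solve the Dirichlet problem for $\mathcal L$ in $e^{-a\sigma}H^{j+2}$, $a=m+d-1$, by the Fourier transform in $\sigma$. This is possible unless $a(a+1)$ is an angular eigenvalue.

(ii) Write $f=\sum_{j\ge0}f_j$, with $f_j$ supported where $R\approx2^j$, and put $F_j=\int_{s_0}^sR^df_j\,ds$. By Proposition \ref{hodo}(ii), $F_j$ vanishes where $R\ll2^j$ and equals a smooth function $c_j(x)$ where $R\gg2^j$. Also
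\[
|\partial_s^{i_0}\partial_x^{i_1}F_j|\lesssim2^{j(-a+i_0d+i_1(d+1))}.
\]
Let $T_j(x)$ be the Taylor polynomial of $c_j$ at $0$ of degree $i=\lfloor a/(d+1)\rfloor$, multiplied by a fixed cutoff in $x$. Then $X_0(F_j-T_j)=f_j$, and
\[
|X^\alpha(F_j-T_j)|\lesssim2^{-ja}\min\big\{(2^j/R)^{i(d+1)},\,(2^j/R)^{(i+1)(d+1)}\big\}.
\]
Since $i(d+1)<a<(i+1)(d+1)$, the sum over $j$ is at most $CR^{-a}$.
\end{proof}

\section{Approximate solutions}

\subsection{Scaled variables}

The local radius and axial length of the long-wave solution are $h_0=R^{-n-1}$ and $l/\ep$, where $l=R^{1-d}$. Define
\begin{equation}\label{small}
\delta=\ep R^{d-n-2},\qquad\nu=\ep R^{d-2n-2},\qquad\kappa=\ep R^{d-2},\qquad\text{so that}\quad\delta^2=\kappa\nu.
\end{equation}
Here $\delta$ is the aspect ratio, $\nu$ compares viscous stress with pressure, and $\kappa$ compares the viscous time across the column with the collapse time. Since $d<2$, all three are at most $C\ep$ and tend to zero at the pinch point.

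From now on, $f=O(w)$ means that each derivative $X^\alpha\partial_Y^\beta(f/w)$ is bounded independently of $\ep$. Likewise $f=o(w)$ means that each such derivative tends to zero uniformly as $\ep\to0$. We write
\[
\bX=h_0(Y+\xi),\qquad Z=Z_0+l\eta,\qquad g=(\xi,\eta).
\]
The deformation gradient $\partial(\bX,Z/\ep)/\partial(Y,x/\ep)$ equals $G\operatorname{diag}(h_0,h_0,R^2)$, where
\[
G=\bI+\delta(X_1\log h_0)\,Y\otimes e_z+\cG g,\qquad
\cG g=\begin{pmatrix}\nabla_Y\xi&\delta h_0^{-1}X_1(h_0\xi)\\ \delta^{-1}\nabla_Y\eta^T&l^{-1}X_1(l\eta)\end{pmatrix}.
\]
With $\Gamma=X_0\log\operatorname{diag}(h_0,h_0,R^2)$, we have
\begin{equation}\label{Jp}
J=h_0^2R^2\det G,\qquad p=p_0h_0^{-2}(\det G)^{-\gamma},\qquad\nabla u=\nu h_0^{-2}(X_0G+G\Gamma)G^{-1}.
\end{equation}

\subsection{Correction to any order}

\begin{prop}\label{app}
For every $N$ and all small $\ep$ there is a smooth $g^a=(\xi^a,\eta^a)$ on $\cS\times\overline\bD$ for which the momentum equation and the stress condition hold up to errors $O(\ep^NR^{-N})$. Moreover $\xi^a=o(\nu^{1/2})Y$, and
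\begin{equation}\label{appb}
\eta^a=o(\nu^{1/2}),\quad G-\bI=o(\nu^{1/2}),\quad\nabla_Y\eta^a=O(\delta^2),\quad h_0^2(p-\Pi)=O(\nu),
\end{equation}
where $\Pi(s,x)$ is the value of $V$ at $|Y|=1$. Each bound implicit in $O(\cdot)$ in \eqref{appb} is independent of $N$ once $\ep$ is small.
\end{prop}

\begin{proof}
{\bf Step 1: the form of the equations.} We look for
\[
\xi=\xi_0Y+\delta^2\xi_1,\qquad\eta=\eta_0+\delta^2\eta_1,
\]
where $U^{\rm I}=(\xi_0,\eta_0)$ are scalars independent of $Y$. Put $U^{\rm II}=(\xi_1,\eta_1)$, $U=(U^{\rm I},U^{\rm II})$ and $a_0=l^{-1}X_1(l\eta_0)$.

Call an expression \emph{regular} if it is a smooth function of $Y,\kappa,\nu$, of finitely many derivatives $X^\alpha\partial_Y^\beta U$, and of fixed elements of $\cC^0(\cS)$. Smoothness is required for small $\kappa,\nu,\xi_0,a_0$, including $\kappa=\nu=0$. The letter $\rr$ denotes any regular expression. Call it \emph{uniform} if it does not involve $Y,\kappa,\nu,U^{\rm II}$.

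The diagonal blocks of $G$ are $(1+\xi_0)\bI+\delta^2\rr$ and $1+a_0+\delta^2\rr$, and the other blocks are $\delta\rr$. This structure is preserved by products, inverses and $X_0$. Hence \eqref{Jp} gives
\[
h_0^2p=p_0\big((1+\xi_0)^2(1+a_0)\big)^{-\gamma}+\delta^2\rr,\qquad
h_0^2\,\bS(\nabla u)=\nu\begin{pmatrix}S_\perp\bI+\delta^2\rr&\delta\mathbf s\\ \delta\mathbf s^T&S_z+\delta^2\rr\end{pmatrix},
\]
with $S_\perp,S_z$ uniform and $\mathbf s$ regular. By the chain rule, the Eulerian derivatives are
\[
h_0\nabla_{\bX}=(1+\xi_0)^{-1}\nabla_Y,\qquad l\partial_Z=(1+a_0)^{-1}X_1+\rr\cdot\nabla_Y,
\]
up to terms $\delta^2\rr X_1$ and $\delta^2\rr\nabla_Y$.

The axial momentum equation is $Z_{ss}+J\partial_Zp-J(\partial_Z\bS_{zz}+\ep^{-1}\dv_{\bX}\bS_{z\perp})=0$. After multiplication by $R^{-d-1}$, its left side is
\[
\mathcal E=\mathcal E_0+\nu\big(\mathcal E_1-(1+\xi_0)(1+a_0)\dv_Y\mathbf s\big)+\kappa\nu\rr,
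\]
with $\mathcal E_0,\mathcal E_1$ uniform. We split it into $\cF_1=\bar{\mathcal E}$ and $\cF_3=\nu^{-1}\tilde{\mathcal E}$.

The slope of the free surface is $\delta\mathsf m$, where $\mathsf m$ is uniform up to $\delta^2\rr$. Apply $h_0^2((p-V)\bI-\bS)$ to the normal $e_r-\delta\mathsf m e_z$. Its component along $e_r$, and its component along $e_z+\delta\mathsf m e_r$ divided by $-\nu\delta$, are
\begin{align*}
\cF_2&=p_0\Big[\big((1+\xi_0)^2(1+a_0)\big)^{-\gamma}-(1+\xi_0)^{-2}\Big]+\nu\rr,\\
\cF_4&=\mathbf s\cdot Y-\mathsf m(S_z-S_\perp)+\delta^2\rr,\qquad\text{both at }|Y|=1.
\end{align*}
The radial momentum equation is $\ep^2\bX_{ss}+J\nabla_{\bX}p-J(\dv_{\bX}\bS_{\perp\perp}+\ep\partial_Z\bS_{\perp z})=0$. After multiplication by $h_0R^{-2}\delta^{-2}$, its left side is
\[
\cF_5=R^{-2d}h_0^{-1}\bX_{ss}+\delta^{-2}(\det G)\,h_0^3\nabla_{\bX}p+\nu\rr.
\]
This is regular, because $h_0^2p$ is uniform up to $\delta^2\rr$.

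Put $\cF^{\rm I}=(\cF_1,\cF_2)$ and $\cF^{\rm II}=(\cF_3,\cF_4,\cF_5)$. Since $\nu=R^{-2n}\kappa$, the problem is
\begin{equation}\label{FF}
\cF^{\rm I}=\cF^{\rm I}_0(U^{\rm I})+\nu\mathcal H^{\rm I}(U)=0,\qquad\cF^{\rm II}=\cF_0^{\rm II}(U)+\kappa\mathcal H^{\rm II}(U)=0.
\end{equation}
Here $\cF_0$ does not depend on $\ep$, and all terms are built from regular expressions, their means and their boundary values.

{\bf Step 2: the limit system.} Eliminating $\xi_0$ from $\cF_0^{\rm I}=0$ gives \eqref{lw}. Thus $\cF^{\rm I}_0(0)=0$. In the linearization at $0$, the second equation expresses $\xi_0$ through $a_0$, and the first then becomes an equation for $P\eta_0$.

For $U^{\rm I}=0$ and $\kappa=\nu=0$, formula \eqref{Jp} gives
\[
\mathbf s=\mu_1R^{a}X_0\big(R^{-a}\nabla_Y\eta_1\big)+\mathbf s_0,\qquad a=2n+5-d,
\]
with a fixed $\mathbf s_0\in\cC^0$. Also, $\cF_5$ is then $-\gamma p_0\nabla_Y\dv_Y\xi_1$ plus an expression which is affine in $\eta_1$. The system $\cF^{\rm II}_0$ can therefore be solved in order. First $\cF_3$ and $\cF_4$ determine the radial field $\mathbf s$. Next Lemma \ref{inv}(ii) and radial integration give $\eta_1$. Finally radial integration of $\cF_5$ gives $\xi_1$.

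By \eqref{dcond}, $a/(d+1)$ is not an integer. So there is $U_0=(0,U_0^{\rm II})\in\cC^0$ with $\cF_0(U_0)=0$. Let $\mathcal X^m=\cC^{m+2n}\times\cC^m$, the factors corresponding to the blocks I and II. The derivative $d\cF_0(U_0)$ is block triangular. By the same steps, Lemma \ref{inv} and \eqref{emb}, it has a continuous right inverse $\mathcal X^{m_1}\to\mathcal X^m$ whenever $0<m<m_1$, on data whose third component has mean zero.

{\bf Step 3: iteration.} Let $b=(2-d)/3$. Suppose that $U-U_0$ has size $\ep$ in $\mathcal X^{2b}$ and that $\cF(U)$ has size $\ep^j$ in $\mathcal X^{(j+2)b}$. By \eqref{FF}, this holds for $U=U_0$ and $j=1$. Solve $d\cF_0(U_0)\dot U=-\cF(U)$ with $\dot U$ of size $\ep^j$ in $\mathcal X^{(j+1)b}$. By Taylor's formula and \eqref{FF}, $\cF(U+\dot U)$ has size $\ep^{j+1}$ in $\mathcal X^{(j+3)b}$. Finitely many steps give the required accuracy.

We have $U^{\rm I}=O(\ep R^{-2n-2b})=o(\nu^{1/2})$, $U^{\rm II}=U_0^{\rm II}+o(1)$ and $\delta=o(\nu^{1/2})$. These give all the bounds but the last. The last one follows from the smallness of $\cF_2$ and the form of $h_0^2p$.
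\end{proof}

\section{Solvability of the linearized problem}

Let $k_1=k+3$. We choose constants in the order $M$, $K$, $N$, $\ep$. In inequalities, $o(1)$ denotes a number which tends to zero with $\ep$ when $M,K,N$ are fixed.

\subsection{Structure of the linearized form}

Let $\fB(g,g')$ be the linearization of \eqref{weak} at $g^a$, with $(\bX',Z')=(h_0\xi',l\eta')$. Write $\xi_b$ and $\tilde\eta_b$ for the values of $\xi\cdot Y$ and $\tilde\eta$ at $|Y|=1$. We regard them as functions which are constant in $Y$. Note that $\overline{\dv_Y\xi}=2\xi_b$.

\begin{lem}\label{lin}
With respect to the measure $R^2ds\,dx\,dY/\pi=R^{1-2d}dm\,dY/\pi$, the form $\fB$ is the sum of the form $\fB_0$ with density
\begin{equation}\label{B0}
-l^{-2}X_0(l\eta)X_0(l\eta')+\gamma p_0\tr\cG g\,\tr\cG g'-4p_0\xi_b\xi_b'
\end{equation}
and a form with density
\begin{equation}\label{B1}
\begin{split}
&-\delta^2h_0^{-2}X_0(h_0\xi)\cdot X_0(h_0\xi')+\nu\,\bS(X_0\cG g):\cG g'+o(\nu^{3/2})X_0\cG g\,\cG g'+O(\nu)\cG g\,\cG g'\\
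&+o(\nu^{1/2})\cG g\,\tr\cG g'+o(\nu^{1/2})\tr\cG g\,\cG g'+o(\nu^{1/2})\xi_b\xi_b'\\
&+\big(c_0+o(\nu^{1/2})\big)(\xi\cdot\nabla_Y\eta'+\xi'\cdot\nabla_Y\eta)+O(\delta^2)\,\xi\cdot\xi'.
\end{split}
\end{equation}
Here $c_0=O(1)$ is independent of $Y$, and unspecified products are contractions with coefficient tensors of the indicated size.
\end{lem}

\begin{proof}
The inertial terms are linear. By \eqref{Jp} the viscous density is
\[
\nu\det G\;\bS\big((X_0G+G\Gamma)G^{-1}\big):(\cG g'\,G^{-1}).
\]
Since $G=\bI+o(\nu^{1/2})$, its linearization has the form shown in the first line of \eqref{B1}.

The pressure contributes $\gamma pJ^{-1}dJ(g)\,dJ(g')-p\,d^2J(g,g')$, where $dJ(g)=J\tr(\cG g\,G^{-1})$. The first part gives the middle term of \eqref{B0}, with errors listed in \eqref{B1}. By \eqref{appb}, replacing $p$ by $\Pi$ in the second part costs $O(\nu)\cG g\,\cG g'$.

It remains to find the second variation of $\mathcal V-\int\Pi\bar J\,dx\,ds$ with $\Pi$ held fixed. Let $y=|Y|$ and $\mathcal A=|\bX|^2$. Then $\bar J=(\mathcal AZ_x)|_{y=1}-\partial_x\int_0^1\mathcal AZ_y\,dy$, so this functional equals
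\[
\int\Big[\big(p_0\log\mathcal A-\Pi\mathcal A\big)Z_x\big|_{y=1}-\Pi_x\int_0^1\mathcal AZ_y\,dy\Big]dx\,ds.
\]
At $g^a$ and $y=1$, the derivative of $p_0\log\mathcal A-\Pi\mathcal A$ in $\mathcal A$ vanishes. Hence the first term has second variation $-4p_0Z_xh_0^2\mathcal A^{-1}\xi_b\xi_b'$. The second term gives the last line of \eqref{B1}, with $c_0=-h_0^2X_1\Pi$.
\end{proof}

Define a weight by $e^{-\omega}=-s+c_1R^{-d}$. If the constant $c_1>0$ is small, then $e^\omega\approx R^d$, and $\omega_0=X_0\omega\in\cC^0$ has a positive lower bound. Put
\[
w_\pm=R^{d-1/2}e^{\pm M\omega},\qquad\fB^M(g,g')=\fB(w_-g,w_+g'),
\]
and define $\fB_0^M$ in the same way. Let $X_1^*=-X_1+O(1)$ be the adjoint of $X_1$ in $L^2(dm)$, and set
\[
\sD g=\begin{pmatrix}\nabla_Y\xi&\delta X_1\xi\\ \delta^{-1}\nabla_Y\eta^T&X_1\eta\end{pmatrix},\qquad q=q(g)=\dv_Y\xi-X_1^*\eta.
\]
We group the quantities which occur into three lists:
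\begin{gather*}
\cN g=\big(\eta,\ \nu^{1/2}\sD g,\ \nu^{1/2}\xi,\ \nu^{1/2}\xi_b,\ \kappa^{-1/2}\tilde\eta,\ \kappa^{-1/2}\tilde\eta_b\big),\\
\cQ g=(q,\ \xi_b),\qquad\cT g=\big(X_0\eta,\ \delta X_0\xi,\ \nu X_0\sD g\big).
\end{gather*}
Since $\kappa^{-1/2}=\nu^{1/2}\delta^{-1}$ and $\bar\xi=0$, the Poincar\'e and trace inequalities on $\bD$ give
\begin{equation}\label{poinc}
\|\cN g\|\lesssim\|\eta\|+\|\nu^{1/2}\sD g\|.
\end{equation}
A \emph{remainder} is a finite sum of terms $\ip{c\,\Phi g}{\Psi g'}$ of the following types.
\begin{itemize}
\item[(a)] $\Phi=\Psi=\nu^{1/2}\sD$, and $c=O(1)$ with bounds independent of $M$, $K$ and $N$.
\item[(b)] $\Phi g$ is an entry of $(\eta,\cQ g,\cT g)$ and $\Psi g'=\eta'$, or $\Phi g=\eta$ and $\Psi$ is an entry of $\cQ$. Here $c=O(1)$, with bounds which may depend on $M$ but not on $K$ or $N$.
\item[(c)] $\Phi$ is an entry of $(\cN,\cQ,\cT)$ and $\Psi$ of $\cN$, or $\Phi$ is an entry of $\cN$ and $\Psi$ of $\cQ$. Here $c=o(1)$.
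\end{itemize}

\begin{lem}\label{struct}
Up to a remainder, $\fB^M(g,g')$ equals
\begin{equation}\label{princ}
-\ip{X_0\eta}{X_0\eta'}-\ip{\delta^2X_0\xi}{X_0\xi'}+\ip{\nu\,\bS((X_0-M\omega_0)\sD g)}{\sD g'}+\gamma p_0\ip q{q'}-4p_0\ip{\xi_b}{\xi_b'}.
\end{equation}
\end{lem}

\begin{proof}
The factors $w_\pm$ cancel $R^{1-2d}$. They replace $X_j$ by $X_j-MX_j\omega+O(1)$ on $g$, and by $X_j+MX_j\omega+O(1)$ on $g'$. So $\cG g$ becomes $\sD g$ plus multiples of $\eta$ and $\delta\xi$, and $\tr\cG g$ becomes $q$ plus a multiple of $\eta$. In the lower order inertial terms we move $X_0$ from $g'$ to $g$. All terms of Lemma \ref{lin} are then of the stated kinds, except the one with coefficient $c_0$. For that term,
\[
\ip{c_0\xi}{\nabla_Y\eta'}=2\ip{c_0\xi_b}{\tilde\eta_b'}-\ip{c_0q}{\tilde\eta'}-\ip{c_0X_1^*\tilde\eta}{\tilde\eta'}.
\]
Add the same identity with $g$ and $g'$ exchanged. The two terms containing $X_1^*$ combine into $\ip{O(1)\tilde\eta}{\tilde\eta'}$. Since $\kappa=o(1)$, the sum is of type (c).
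\end{proof}

\subsection{A modified problem and the basic estimate}

We first add a penalty on the mean axial displacement and study
\begin{equation}\label{mod}
\fA(g,g'):=\fB^M(g,g')-K\ip{\bar\eta}{\bar\eta'}=\ip F{\cN g'}+\ip{F_1}{\cQ g'}.
\end{equation}
To avoid boundary terms in time and at the pinch point, we transfer it to a torus $\bT^2\supset\cS$ by making $s$ periodic with period $|s_0|+2$.

Let $\varrho>0$ be smooth on $\bT^2\setminus\{0\}$, with $\varrho(a^ds,a^{d+1}x)=a\varrho(s,x)$ near $0$ for $0<a\le1$. By Proposition \ref{hodo}, $\log(R\varrho)\in\cC^0$. Rescale each annulus $\varrho\approx2^{-j}$ to unit size, and use a partition of unity and Seeley's extension \cite{Se} across $s=0$ and $s=s_0$. This extends $\log(R\varrho)$, $\log\omega_0$, the coefficients $c$ of the remainder, and $F,F_1$ to $\bT^2\setminus\{0\}$, with the same bounds up to constants.

Let $0\le\psi\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<\tau\le\tau_1=\max\varrho$, multiply all the extended functions by $\psi(\varrho/\tau)$, and replace $\varrho$ by $\tau+\psi(\varrho/\tau)(\varrho-\tau)$. This defines $R$ and $\omega_0$ on $\bT^2$. The previous formulas then define $X_j$, $dm$, $\delta$, $\nu$, $\kappa$, and Lemma \ref{struct} defines $\fA$. The result has smooth coefficients on $\bT^2$, obeys all the above bounds uniformly in $\tau$, and agrees with \eqref{mod} on $\cS\cap\{\varrho>2\tau\}$. For $\tau=\tau_1$ its coefficients are constant and its remainder is zero.

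\begin{lem}\label{div}
On $\bT^2\times\bD$, for each smooth $q$ there is $g^q=(\xi^q,\eta^q)$ with $q(g^q)=q$ and
\begin{gather*}
2\|\xi^q_b\|\le\|q\|,\qquad\|\sD g^q\|+\|\delta^{-1}\eta^q\|\lesssim\|q\|,\\
\|X_0\eta^q\|+\|\delta X_0\xi^q\|\lesssim\|\delta X_0q\|+o(1)\|q\|.
\end{gather*}
\end{lem}

\begin{proof}
Let $\mathcal K=X_1^*\delta^2X_1$. For each $s$ solve $\Delta_Y\varphi-\mathcal K\varphi=q$ with $\varphi=0$ at $|Y|=1$, and put $g^q=(\nabla_Y\varphi,\delta^2X_1\varphi)$. Since $\mathcal K$ commutes with $\nabla_Y$,
\[
\|\Delta_Y\varphi\|^2+2\|\delta X_1\nabla_Y\varphi\|^2+\|\mathcal K\varphi\|^2=\|q\|^2.
\]
As $2\xi_b^q=\overline{\Delta_Y\varphi}$, the first two bounds follow. The function $\varphi_0=X_0\varphi$ vanishes at $|Y|=1$ and satisfies
\[
\Delta_Y\varphi_0-\mathcal K\varphi_0=X_0q+O(\delta^2)\big(X_1\varphi_0,\ \varphi_0,\ X_1^2\varphi,\ X_1\varphi,\ \varphi\big).
\]
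Testing with $\delta^2\varphi_0$ and using Poincar\'e's inequality on $\bD$, we get $\|\delta\nabla_Y\varphi_0\|+\|\delta^2X_1\varphi_0\|\lesssim\|\delta X_0q\|+o(1)\|q\|$. This gives the last bound.
\end{proof}

Define
\[
E_0^2=\|\eta\|^2+\|X_0\eta\|^2+\|\delta X_0\xi\|^2+\|\cQ g\|^2+\|\nu^{1/2}\sD g\|^2,\qquad E_1=\|\nu^{1/2}X_0\sD g\|,
\]
and $E=E_0+E_1$. The next estimate is the key to the construction.

\begin{prop}\label{basic}
If $M$ is large, $K\ge K(M)$ and $\ep$ is small, then smooth solutions of \eqref{mod} on $\bT^2\times\bD$ satisfy
\[
E\lesssim\|F\|+\|F_1\|+\|X_0F_1\|,
\]
uniformly in $\ep$ and $\tau$. The same holds for finite systems in which each equation has the principal part \eqref{princ} and the penalty term, and the remainders couple the unknowns.
\end{prop}

\begin{proof}
{\bf Step 1: Korn's inequality.} For fixed $s$ take a variable $z_1$ with $\partial_{z_1}=\delta X_1$. The field $(\xi,\eta/\delta)$ has gradient $\sD g+O(1)\eta$ in $(Y,z_1)$. Cut the cylinder into pieces of length between one and two. On each piece $\nu$ is comparable to a constant, and the antisymmetric part of the gradient has mean zero by equivariance. Korn's inequality on the pieces, with $\mu_1,\mu_2>0$, gives
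\begin{equation}\label{korn}
\|\nu^{1/2}\sD g\|^2\lesssim\ip{\nu\,\bS(\sD g)}{\sD g}+\|\nu^{1/2}\eta\|^2.
\end{equation}

{\bf Step 2: the reflected test function.} Take $g'=2g^q-g$ with $q=q(g)$. Then $q'=q$. By Lemma \ref{div}, the last two terms of \eqref{princ} are at least
\[
p_0\big(\gamma\|q\|^2+\|2\xi_b\|^2-2\|2\xi_b\|\,\|q\|\big)\ge c\|\cQ g\|^2,
\]
because $\gamma>1$.

Since $\delta=\kappa^{1/2}\nu^{1/2}$, we have $\|\delta X_0q\|\le o(1)E$. By Lemma \ref{div}, the contribution of $g^q$ to the inertial, viscous and penalty terms is therefore $o(1)E^2$. The contribution of $-g$ to these terms is at least
\[
\|X_0\eta\|^2+\|\delta X_0\xi\|^2+(cM-C)\|\nu^{1/2}\sD g\|^2+K\|\eta\|^2-o(1)E^2.
\]
Here we integrated $\ip{\nu\,\bS(X_0\sD g)}{\sD g}$ by parts, and used \eqref{korn} and $\|\tilde\eta\|\le o(1)E$. The remainder is at most
\[
C\|\nu^{1/2}\sD g\|^2+C_M\|\eta\|E_0+o(1)E^2,
\]
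with $C$ independent of $M$. Choosing first $M$ and then $K$, we obtain
\begin{equation}\label{E0}
E_0^2\lesssim o(1)E^2+(\|F\|+\|F_1\|)E_0.
\end{equation}

{\bf Step 3: the time derivative.} Write $[X_1,X_0]=\beta_0X_0+\beta_1X_1$, and take $g'=(X_0\xi+\beta_1\xi,\ X_0\eta)$. The term $\beta_1\xi$ is included so that
\[
\cQ g'=X_0\cQ g+\beta_1\cQ g+O(1)(\eta,X_0\eta).
\]
Also $\|\nu^{1/2}(\sD g'-X_0\sD g)\|\lesssim E_0$, and $\|\cN g'\|+\|X_0\cN g\|\lesssim E$ as in \eqref{poinc}.

After integration by parts in $X_0$, the inertial terms, the penalty and the last two terms of \eqref{princ} are bounded by $CE_0^2$. By \eqref{korn} for $g'$, the viscous term is at least $cE_1^2-CE_0E$. Remainder terms with $\Psi$ in $\cN$ are bounded by $CE_0E+o(1)E^2$. In those with $\Psi$ in $\cQ$ we move $X_0$ onto the first factor, which lies in $\cN g$, and obtain the same bound. We treat $F_1$ in the same way. Hence
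\[
E_1^2\lesssim E_0^2+\|F\|^2+\|F_1\|^2+\|X_0F_1\|^2.
\]
Together with \eqref{E0} this proves the estimate. For a system, we sum over the components.
\end{proof}

\subsection{Existence and regularity for the modified problem}

For a constant $C_0$ to be fixed below, let
\[
\tn g=\big\|\delta^{C_0}(g,X_0g,\sD g,X_0\sD g)\big\|_{H^{k_1}},\qquad\mathcal D=H^{k_1}\times H^{k_1+1}.
\]

\begin{prop}\label{modsol}
There is $C_0$, depending only on $k$, such that the following holds for large $M$, large $K$ and small $\ep$. There is a linear map $(F,F_1)\mapsto g$ which solves \eqref{mod} on $\cS\times\bD$ and satisfies, uniformly in $\ep$,
\[
\tn g+\|\bar\eta\|_{H^{k_1+1}}\lesssim\|(F,F_1)\|_{\mathcal D}.
\]
\end{prop}

\begin{proof}
It suffices to prove this on $\bT^2$ for smooth data, uniformly in $\tau$. The solution operators then have a weak limit on compact subsets of $\cS$ along a sequence $\tau\to0$.

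{\bf Step 1: existence.} Fix $\ep$ and $\tau$, and let $\mathsf H$ be the equivariant part of $H^1(\bT\times\bD)$. The form $\fA$ defines a bounded operator
\[
\{g:\ g,g_s\in L^2_s\mathsf H,\ g_{ss}\in L_s^2\mathsf H^*\}\to L^2_s\mathsf H^*.
\]
Every element of the target has the form $\ip F{\cN g'}$. By Proposition \ref{basic}, density and the equation for $g_{ss}$, the operator is bounded below, locally uniformly in $\tau$. It depends continuously on $\tau$.

For $\tau=\tau_1$, expand in Fourier series in $(s,x)$. On a mode with $X_0=i\lambda$, the form is a compact perturbation of
\[
\big(\gamma p_0+\mu_*\nu(i\lambda-M)\big)\ip{\dv_Y\xi}{\dv_Y\xi'}+\mu_1\kappa^{-1}(i\lambda-M)\ip{\nabla_Y\eta}{\nabla_Y\eta'},
\]
where $\mu_*=\mu_2+\frac43\mu_1$. Both coefficients are nonzero, so each mode is a Fredholm problem of index zero. It is injective, hence solvable. The method of continuity now gives invertibility for all $\tau$. Difference quotients show that the solution is smooth in $(s,x)$ with values in $H^1(\bD)$, which suffices for the proof of Proposition \ref{basic}.

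{\bf Step 2: derivatives in $(s,x)$.} Let $g_\alpha=X^\alpha g$, and use $(X^\alpha)^*g'$ as a test function, for all $|\alpha|\le j\le k_1$. The commutator of $X^\alpha$ with $X_0$, $X_1$ or $X_1^*$ is a combination of the $X^\beta$ with $|\beta|\le|\alpha|$. Derivatives of the coefficients have the same size as the coefficients. So the commutators have the following effects.
\begin{itemize}
\item In $\ip q{q'}$ and in the axial inertia they give terms of type (b). In the radial inertia they give terms of type (c).
\item In the viscous term, the commutator with $X_0$ is of type (a), with bounds depending on $k$ but not on $M$. The commutators with $X_1$ are of types (b) and (c).
\item Derivatives of $\nu$, $\delta$ and $\omega_0$ in the viscous term involve only $g_\beta$ with $|\beta|<j$. We put these terms into $F$.
\item Remainders give remainders.
\end{itemize}
Thus $(g_\alpha)_{|\alpha|\le j}$ solves a system as in Proposition \ref{basic}. By induction on $j$,
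\begin{equation}\label{tang}
\sum_{|\alpha|\le k_1}E(g_\alpha)\lesssim\|(F,F_1)\|_{\mathcal D}.
\end{equation}
Since $X_1^*\bar\eta=2\xi_b-\bar q$, this bounds $\bar\eta$ in $H^{k_1+1}$.

{\bf Step 3: derivatives in $Y$.} Let $v=(g,X_0g,\sD g,X_0\sD g)$ and $\mathcal Y_j=\delta^{-b_j}H^{k_1-j}(\bT^2;H^j(\bD))$, where derivatives on $\bT^2$ are taken with $X^\alpha$. We show by induction that $v$ is bounded by the data in $\mathcal Y_j$ for $j\le k_1$, with $b_j$ depending only on $j$. For $j=0$ this follows from \eqref{tang}, since $\nu^{-1/2}\lesssim\delta^{-1}$.

Assume it holds up to $j$, and write $\equiv$ for equality modulo terms bounded by the data in $\mathcal Y_{j+1}$. Put
\[
\mathbf a=\kappa^{-1/2}\nabla_Y\eta,\qquad e=\dv_Y\xi-2\xi_b.
\]
Since $\xi$ is radial, $\nabla_Y\xi=\xi_b\bI+\mathsf Le$. Here $\mathsf L=\nabla_Y^2\Delta_Y^{-1}$, with Neumann conditions, is bounded on every $H^i(\bD)$, and $\dv_Y\mathsf Le=\nabla_Ye$. The functions $g$, $X_ig$ and $X_0X_1g$ are $\equiv0$, because their $Y$-gradients involve at most one $X$-derivative of $v$. Boundary values and means are also $\equiv0$.

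Take test functions supported in $|Y|<1$. Let $\mathbf t$ and $\mathbf T$ be the total coefficients of $\kappa^{-1/2}\nabla_Y\eta'$ and of $\nabla_Y\xi'$ in \eqref{mod}. The equation expresses $\dv_Y\mathbf t$ and $\dv_Y\mathbf T$ through at most one $X$-derivative of $v$ and of the data, with coefficients bounded by a fixed power of $\delta^{-1}$. A radial vector field is one derivative smoother than its divergence, so $\mathbf t\equiv0$. By equivariance $\dv_Y\mathbf T$ is the gradient of a function $\mathsf P\mathbf T$ of mean zero, and $\mathsf P\mathbf T\equiv0$. The operator $\mathsf P$ is bounded on every $H^i(\bD)$; for $i=0$ this is Ne\v cas's inequality. By Lemma \ref{struct}, these two relations read
\begin{equation}\label{ode}
\begin{split}
\mu_1(X_0-M\omega_0)\mathbf a&\equiv O(1)\mathbf a+o(1)(\mathbf a,X_0\mathbf a,e,\nu X_0e),\\
\gamma p_0e+\mu_*\nu(X_0-M\omega_0)e&\equiv o(1)(\mathbf a,X_0\mathbf a,e,\nu X_0e).
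\end{split}
\end{equation}
The coefficients on the right are operators on $H^i(\bD)$ of the indicated size, and $O(1)$ is independent of $M$.

The left sides are periodic ordinary differential operators in $s$. Fix $i\le j+1$ and use the norm of $\delta^{-b_{j+1}}H^{k_1-j-1}(\bT^2;H^i(\bD))$. Commute with $X^\alpha$, and multiply by $-\mathbf a$ and by $e$ respectively. For $M$ large in terms of $k$, and $\ep$ small, we find that both operators are invertible, and that the left sides control
\[
M\|\mathbf a\|+\|X_0\mathbf a\|\qquad\text{and}\qquad\|e\|+\|\nu X_0e\|
\]
in this norm, with constants independent of $M$. So \eqref{ode} is uniquely solvable, by a Neumann series, both for $i=0$ and for $i=j+1$. Hence $(\mathbf a,e)$ coincides with the solution for $i=j+1$. This closes the induction, and we take $C_0=\max b_j$.
\end{proof}

\subsection{Removal of the penalty}

We have $w_-\approx R^{-m}$ with $m=Md-d+\frac12$. Choose $M$ so that $m$ is allowed in Lemma \ref{inv}(i).

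\begin{prop}\label{full}
For small $\ep$ there is a linear map $\mathbf H:F\mapsto g$ such that $\fB^M(g,g')=\ip F{\cN g'}$ for all test functions on $\cS\times\overline\bD$, and $\tn g\lesssim\|F\|_{H^{k_1}}$ uniformly in $\ep$.
\end{prop}

\begin{proof}
For $f=f(s,x)$ define
\[
g_f=\Big(-\frac{n+1}2a_fY,\ f\Big),\qquad a_f=(lw_-)^{-1}X_1(lw_-f).
\]
The conjugated trace of $\cG g_f$ is $-na_f$, and $\gamma n=n+1$. Hence the terms with $\xi_b'$ in \eqref{B0} cancel, and
\begin{equation}\label{lift}
\fB_0^M(g_f,g')=\ip{w_-^{-1}P(w_-f)}{\bar\eta'}.
\end{equation}
Since $\nabla_Yf=0$, the norm $\|f\|_{H^{k_1+3}}$ controls $\sD g_f$ and $\cN g_f$ in $H^{k_1+1}$, and $X_0^2g_f$ in $H^{k_1}$, uniformly in $\ep$. Insert $g_f$ into \eqref{B1}. Move $X_0$ onto $g_f$ in the radial inertia, and rewrite the $c_0$ term as in Lemma \ref{struct}. Each term is then a pairing with $\cN g'$, or a pairing of $\cN g_f$ with $\cQ g'$, with a factor $o(1)$ to spare. Therefore
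\begin{equation}\label{err}
(\fB^M-\fB^M_0)(g_f,g')=\ip{\widehat F}{\cN g'}+\ip{\widehat F_1}{\cQ g'},\qquad\|(\widehat F,\widehat F_1)\|_{\mathcal D}\le o(1)\|f\|_{H^{k_1+3}}.
\end{equation}

Given $(F,F_1)\in\mathcal D$, let $g$ be the solution from Proposition \ref{modsol}. By Lemma \ref{inv}(i), we can solve $w_-^{-1}P(w_-f)=-K\bar\eta$ with $\|f\|_{H^{k_1+3}}\lesssim\|(F,F_1)\|_{\mathcal D}$. By \eqref{lift} and \eqref{err}, $g+g_f$ solves the problem without penalty, with data $(F+\widehat F,F_1+\widehat F_1)$. The linear map $(F,F_1)\mapsto(\widehat F,\widehat F_1)$ has norm $o(1)$ on $\mathcal D$. A Neumann series finishes the proof.
\end{proof}

\section{Pinch-off for the nonlinear problem}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: the nonlinear terms.} The function
\[
V_e=p_0h_0^{-2}\big(1+2Y\cdot\xi+|\xi|^2\big)^{-1}
\]
equals $V$ at $|Y|=1$. By the divergence theorem, $d\mathcal V=\frac1\pi\int J\dv(V_e\chi)\,dY\,dx\,ds$, where $\chi=h_0(\xi',\eta'/\delta)$. The inertial terms in \eqref{weak} are linear. By \eqref{Jp}, the density of all the other terms with respect to $R^{1-2d}dm\,dY/\pi$ is a smooth function of $(\xi,G,X_0G)$, with coefficients $O(1)$, paired with $(\xi',\eta'/\delta,\sD g')$. So the nonlinear terms contain only quantities which occur in $\tn\cdot$, and no derivative is lost.

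{\bf Step 2: the contraction.} We seek a solution $g^a+w_-g$, and test with $w_+g'$. Then \eqref{weak} becomes
\[
\fB^M(g,g')=\ip{F^a+F(g)}{\cN g'}.
\]
Here $F^a$ comes from the errors in Proposition \ref{app}, and $F(g)$ is $w_-^{-1}$ times a Taylor remainder of second order in $w_-g$.

Let $C_1=2C_0+2$, which does not depend on $M$. We take $M$ so large that also $w_-\delta^{-C_1}=O(\ep^{-C_1}R^{-1})$. The space $H^{k_1}$ is an algebra, since $\cS\times\bD$ has dimension four. On the ball $\tn g\le\ep^{C_1+1}$ we therefore have $F(0)=0$ and
\[
\|F(g_1)-F(g_2)\|_{H^{k_1}}\lesssim\ep^{-C_1}\big(\tn{g_1}+\tn{g_2}\big)\tn{g_1-g_2}.
\]
Now choose $N$ so large that $\|F^a\|_{H^{k_1}}\lesssim\ep^{C_1+2}$. For small $\ep$, the map $g\mapsto\mathbf H(F^a+F(g))$ is a contraction of the ball. Its fixed point gives an exact solution of \eqref{weak}.

By Sobolev embedding, the correction $w_-g$, its images under $X_0$, $\cG$ and $X_0\cG$, and their derivatives $X^\alpha\partial_Y^\beta$ up to order $k$ are bounded by $C\ep R^{-1}$. Together with \eqref{appb}, this shows that for the exact solution $\xi$, $\eta$, $X_0\xi$, $X_0\eta$ and $G-\bI$ tend to zero uniformly as $\ep\to0$, with $k$ such derivatives. They also tend to zero at the pinch point.

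{\bf Step 3: return to Eulerian coordinates.} Fix $s<0$. For fixed $y=|Y|$, the map $x\mapsto Z$ is an increasing diffeomorphism of $\mathbb R$. At fixed $Z$, the radius $|\bX|$ increases strictly with $y$, because $J>0$. So the flow map is a diffeomorphism onto a domain $\{r\le h(t,z)\}$. We obtain a classical solution of \eqref{mhd}, \eqref{fields} on $[0,T)$, with $T=|s_0|/\ep$ and mass $\pi L$. Its radius, density and velocity satisfy
\begin{equation}\label{final}
h=R^{-n-1}(1+\xi_b),\qquad\rho=\frac{R^{2n}}{\det G},\qquad u_z=2W+Rl^{-1}X_0(l\eta),\qquad|u_r|\lesssim\delta R.
\end{equation}
Statement 1) follows from the choice of $s_0$, for small $\ep$, since $\partial_z=\ep\partial_Z$ and the radial velocity is $\ep\bX_s$.

The extension in 2) holds because $\cS$ contains all points $(0,x)$ with $x\ne0$. Since $R_1^{-n-1}<r_w$, we have $\sup h<r_w$ for small $\ep$. By \eqref{final}, the three energies are bounded by $CL\int R^2(1+|\log R|)\,dx$. This is bounded in time, because $R\lesssim|x|^{-1/(d+1)}$ and $d>1$.

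Finally, integrate $\partial_xZ_0=R^2$ using Proposition \ref{hodo}(ii). Near the origin this gives
\[
R^{-1}\approx|s|^{1/d}+|Z_0|^{1/(d-1)}.
\]
The same holds with $Z=Z_0+R^{1-d}\eta$ in place of $Z_0$, because $\eta$ is small. Since $\eta\to0$ at the pinch point, the ratio of the values of $R$ at two particles with the same $(t,z)$ tends to one there. Now \eqref{final} gives \eqref{shape}, and the limit for $\min_zh$ follows from the limit for $\max_xR$. This proves 3).
\end{proof}

\end{document}
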